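\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\Sph}{\mathbb S}
\newcommand{\fF}{\mathfrak F}
\newcommand{\sO}{\mathcal O}
\newcommand{\Fin}{\mathsf{Fin}}
\newcommand{\Pro}{\mathsf{Pro}}
\newcommand{\Einf}{\mathcal E_\infty}
\newcommand{\ol}{\overline}
\newcommand{\ul}{\underline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
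\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator*{\colim}{colim}

\title{Lubin--Tate spectra of imperfect fields and higher Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Goerss--Hopkins--Miller theorem to imperfect fields. For a formal group of height $n$ over a field $\kappa$ of finite $p$-rank, we classify all $\Einf$ structures on the associated Lubin--Tate spectrum, at every height and prime. Each one is the ring of fixed points of the Morava $E$-theory of $\ol\kappa$ under an $n$-truncated profinite group, whose higher homotopy groups account for the inseparable part of $\ol\kappa/\kappa$. We determine which groups occur when $\kappa$ is separably closed. As an application, we show that in heights $n\ge4$ these $\Einf$ structures are not determined by their power operations.
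\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By the theorem of Goerss, Hopkins and Miller \cite{GH}, a formal group $\Gamma$ of height $n$ over a perfect field $k$ determines an $\Einf$ ring $E(k,\Gamma)$, its Morava $E$-theory. Perfection is lost as soon as one passes from one height to another. The localization $L_{K(n)}E_{n+1}$ has residue field $\F_q((u_n))$. More generally,
\[ L_{K(n)}L_{K(n+1)}\cdots L_{K(n+d-1)}E_{n+d} \]
has as residue field a $d$-fold iterated Laurent series field. VanKoughnett \cite{VK} described $\pi_0L_{K(n)}E_{n+1}$ in terms of deformations of formal groups. He then showed that the uniqueness in the Goerss--Hopkins--Miller theorem fails for $L_{K(1)}E_2$, and raised the question of higher heights. The goal of this paper is to find the theorem that replaces uniqueness.

Let $\kappa$ be a field of characteristic $p$ and finite \textbf{$p$-rank} $d$, meaning that $[\kappa:\kappa^p]=p^d$. Let $\Gamma$ be a formal group of height $n<\infty$ over $\kappa$. A \textbf{lift} of $(\kappa,\Gamma)$ is an even periodic $\Einf$ ring $B$ such that $\pi_0B$ is a complete regular local ring with regular parameters $p,v_1,\dots,v_{n-1}$, together with an identification of its residue field and the formal group over it with $(\kappa,\Gamma)$. By the theorems of Cohen, Lubin--Tate and Landweber, all lifts have the same underlying homotopy commutative ring spectrum. So to classify lifts is to classify $\Einf$ structures on that spectrum. The localizations above are examples.

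By a \textbf{higher group} we mean a group object $G$ in profinite spaces such that $\pi_jG$ is pro-$p$ for $j\ge1$ and zero for $j>n$. We will see that the continuous Morava $K$-theory of $G$ is the ring of functions on an affine group scheme $G_\Gamma$ over $\kappa$. An ordinary profinite group gives a constant group scheme. The group $K(\Z_p,j)$ gives the Tate module $T_p\Lambda^j\Gamma$ of an exterior power of $\Gamma$, which is connected and nonreduced. A purely inseparable extension can be a torsor under such a group scheme.

\begin{definition}
A \textbf{Galois structure} on $(\kappa,\Gamma)$ is a higher group $G$, together with an action of $G_\Gamma$ on $\Spec\ol\kappa$ that makes it a torsor over $\Spec\kappa$.
\end{definition}

Here $\ol\kappa$ is the algebraic closure, not the separable closure. The action is purely algebraic data. It lifts uniquely to an action of $G$ on $E(\ol\kappa,\Gamma)$, in the sense of Lemma \ref{quotient}.

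\begin{thm}[Theorem \ref{classification}]\label{intro1}
The construction $G\mapsto E(\ol\kappa,\Gamma)^{hG}$ is a bijection from equivalence classes of Galois structures on $(\kappa,\Gamma)$ to equivalence classes of lifts of $(\kappa,\Gamma)$.
\end{thm}

In fact we prove an equivalence of moduli spaces. We also describe the groups that appear.

\begin{thm}[Theorems \ref{classification} and \ref{realization}]\label{intro2}
In any Galois structure, $\pi_0G$ is the absolute Galois group of $\kappa$, and $\pi_jG\cong\Z_p^{r_j}$ for $1\le j\le n$, where
\[ d=\sum_{j=1}^n r_j\binom{n-1}{j-1}. \]
If $\kappa$ is separably closed, then every connected higher group with such homotopy groups occurs, whatever the $k$-invariants of its classifying space.
\end{thm}

For $d=0$ there is no higher homotopy and one recovers uniqueness. For large $d$, the classification contains that of the simply connected $p$-complete $(n+1)$-types with free homotopy groups of the given ranks. Some of this information is invisible in the coefficient ring.

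\begin{thm}[Corollary \ref{hidden}]\label{intro3}
For every $p$ and every $n\ge4$, there are lifts $B$ and $B'$ of one formal group of height $n$ such that $\pi_*B$ and $\pi_*B'$ are isomorphic as rings with power operations, but $B$ and $B'$ are not equivalent as $\Einf$ rings.
\end{thm}

The case $d=1$ of Theorem \ref{intro1} also yields exotic $\Einf$ structures on $L_{K(n)}E_{n+1}$ for all $n$ (Corollary \ref{exotic}).

\subsection{Other approaches}
The examples in \cite{VK} are built from $\theta$-algebras by $K(1)$-local obstruction theory. Wu \cite{Wu} describes the power operations of the standard structure on $L_{K(n)}E_{n+1}$ at all heights. Lurie \cite{Ell2} constructs $\Einf$ rings over imperfect fields from $p$-divisible groups. None of these is a classification, and Theorem \ref{intro3} shows that power operations alone cannot give one.

Galois extensions with $\pi$-finite Galois groups are studied in \cite{BCSY} and \cite{CGT}, building on Hopkins--Lurie \cite{HL}. The closest precedent for Theorem \ref{intro1} is the higher Kummer theory of \cite{BCSY}, in which extracting a $p$th root of a strict unit is a Galois extension with group $K(\Z/p,n)$. The idea of treating inseparable extensions as torsors under infinitesimal group schemes is classical \cite{Chase}.

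Our method is to suspend the augmented algebra $E\otimes_BE$ repeatedly, much as Ravenel and Wilson \cite{RW} climb the tower of Eilenberg--MacLane spaces. Each suspension is dual to a formal group. Ganter's formula for symmetric powers \cite{Ganter} expresses its logarithm through Hecke operators, in the manner of Honda \cite{Honda}. The main step is to prove that this formal group is $p$-divisible. We do this by showing that its $p$-torsion is isotropic for a symplectic form, an argument modelled on the $\delta$-regularity of integrable systems \cite{Ngo}. A slope estimate then shows that the process stops after $n$ steps, and we recover $G$ by delooping.

\subsection{Outline of the paper}
Section 2 contains the algebraic geometry, including the criterion for $p$-divisibility (Proposition \ref{divisible}). Section 3 collects the homotopy theory we use. Section 4 studies cochains on profinite spaces and constructs a lift from a Galois structure. Section 5 proves that $E\otimes_BE$ is a cochain algebra. Section 6 deduces the classification and its applications.

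\subsection{Notation}
The prime $p$ and the height $n\ge1$ are fixed. Unless we say otherwise, $\Einf$ rings are $K(n)$-local, and so are their tensor products and colimits. We write $\Sph$ for the $K(n)$-local sphere, and $\Spec A$ for $A$ regarded as an object of the opposite $\infty$-category. If $A$ is an augmented $R$-algebra, then $\Sigma A=R\otimes_AR$ is its suspension \emph{as an algebra}. Thus $\Spec\Sigma A$ is a group object over $\Spec R$.

Throughout, $k$ is an algebraically closed field of characteristic $p$, $W=W(k)$ has Frobenius $\sigma$, and $E=E(k,\Gamma)$. The ideal $(p,v_1,\dots,v_{n-1})$ is denoted $I$. We write $L$ with a subscript for the cotangent complex of ordinary rings, and $G^0$ for the identity component of a group $G$.

\section{Background on group schemes}

\subsection{Torsors over imperfect fields}
For a $k$-algebra $R$ with a chosen $k$-point, put $h_i(R)=H_i(L_{R/k}\otimes_Rk)$. For an affine group scheme $N$ over any field, we form $h_i(N)$ at the identity. The finite type quotients of $N$ are local complete intersections, so $h_i(N)=0$ for $i>1$. A short exact sequence of group schemes gives a long exact sequence of the $h_i$. We call $N$ \textbf{pro-infinitesimal} if its finite type quotients are infinitesimal.

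Let $\G=\Spf k[[y_1,\dots,y_e]]$ be a connected $p$-divisible group. The colimit of $k[[y]]$ along $[p]$ is its perfection. Hence
\begin{equation}\label{tate torsor}
\Spec k[[y]]_{\mathrm{perf}}\longrightarrow\Spec k[[y]]
\end{equation}
is a torsor under $T_p\G=\lim\G[p^a]$, and $\sO(T_p\G)$ is
\begin{equation}\label{semiperfect}
k[y_1^{1/p^\infty},\dots,y_e^{1/p^\infty}]/(y_1,\dots,y_e).
\end{equation}
This ring has $h_0=0$ and $\dim h_1=e$.

\begin{lemma}\label{criterion}
Let $\kappa$ be separably closed, with algebraic closure $k$. Let $\Spec R\to\Spec\kappa$ be a torsor under a pro-infinitesimal group scheme $N$, and let $R\to k$ be its unique $k$-point. If $L_{R/\F_p}\otimes_Rk=0$, then $R=k$.
\end{lemma}

\begin{proof}
Write $R=\colim R_a$, where the $R_a$ are the torsors under the finite type quotients of $N$. They are Artinian local rings. Since $R_a\to R$ is a torsor under an affine $\kappa$-group scheme, $H_2(L_{R/R_a}\otimes k)=0$. So $H_1(L_{R_a/\F_p}\otimes k)$ injects into $H_1(L_{R/\F_p}\otimes k)=0$. By the Andr\'e--Quillen criterion $R_a$ is regular, hence a field. Thus $R$ is a field with $\Omega_{R/\F_p}=0$, so it is perfect.
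\end{proof}

\begin{lemma}\label{versal}
Let $\kappa$ be separably closed of $p$-rank $d$, with algebraic closure $k$. Let $N$ be a pro-infinitesimal group scheme over $\F_p$ with $\sO(N)$ countable, $h_0(N)=0$ and $\dim h_1(N)=d$. Then $\Spec k\to\Spec\kappa$ admits the structure of an $N$-torsor.
\end{lemma}

\begin{proof}
Write $N$ as the limit of a tower of finite quotients $N_a$. The maps $h_1(N_a)\to h_1(N)$ are injective, so we may assume they are all bijective. Embed $N_1$ in $GL_m$, and let $\pi:GL_m\to U=GL_m/N_1$. Both schemes are smooth, so the transitivity triangle makes $h_1(N)\otimes\sO$ a rank $d$ subbundle of $\pi^*\Omega_U$. On a dense open subset of $U$, choose \'etale coordinates $z_i$ such that this subbundle projects isomorphically to the span of $dz_1,\dots,dz_d$.

Let $x_1,\dots,x_d$ be a $p$-basis of $\kappa$. As $\kappa$ is separably closed, for general $a_i\in\kappa$ this open set has a $\kappa$-point with $z_i=x_i+a_i^p$ for $i\le d$ and $z_i=a_i^p$ for $i>d$. The fiber of $\pi$ there is an $N_1$-torsor whose boundary map $h_1(N)\otimes k\to\Omega_\kappa\otimes k$ is bijective.

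The lifts of an $N_a$-torsor to $N_{a+1}$ form a gerbe of finite type over $\kappa$. This is a smooth stack, so it has a $\kappa$-point. We obtain an $N$-torsor $\Spec R$ with the same boundary map. Then $L_{R/\F_p}\otimes k=0$, and Lemma \ref{criterion} applies.
\end{proof}

\subsection{Slopes}
We normalize the slopes of a $\sigma^n$-linear operator so that $p\sigma^n$ has slope $1$.

\begin{lemma}\label{slopes}
Let $\G$ be a $p$-divisible group over $W$ whose Cartier dual $\fF$ is connected. Let $\Psi:\G\to(\sigma^n)^*\G$ lift the $n$-fold Frobenius. Then the slopes of $\Psi$ on $\Lie\fF$ lie in $[0,n)$, and every slope of $\Psi$ on $\omega_\G$ is among them.
\end{lemma}

\begin{proof}
On the contravariant Dieudonn\'e module $D$ of $\G_k$, the map $\Psi$ acts as $F^n$. It respects the Hodge sequence $0\to\omega_\G\to D\to\Lie\fF\to0$. Its slopes on $D$ lie in $[0,n)$, because $\G_k$ has no multiplicative part. Suppose a slope $\lambda$ of $D$ does not occur in $\Lie\fF$. Let $D_\lambda$ be the intersection of $D$ with the slope $\lambda$ part of $D[1/p]$. Then $D_\lambda\subset\omega_\G$. Since $F\omega_\G\subset pD$, we get $FD_\lambda\subset pD_\lambda$, so $\lambda\ge n$. This is a contradiction.
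\end{proof}

\subsection{A criterion for \texorpdfstring{$p$}{p}-divisibility}
We use the de Rham--Witt complex $W\Omega^*_L$ of a field $L$ of characteristic $p$ \cite{Illusie,BLM}. It is $p$-complete and $p$-torsion-free, and $F$ is injective. Moreover $dF=pFd$, $FdV=d$, and $d^{-1}(p^aW\Omega^*_L)=F^aW\Omega^*_L$. The projection to $\Omega^*_L$ kills the image of $dV$.

\begin{lemma}\label{isotropy}
Let $\eta\in W\Omega^2_L$. If $p\eta$ and $\eta-p^{n-1}F^n\eta$ are both exact, then $\eta$ maps to zero in $\Omega^2_L$.
\end{lemma}

\begin{proof}
First, if $p^{n-1}F^n\xi$ is exact, then so is $F\xi$. Indeed, if $p^{n-1}F^n\xi=d\gamma$, then $\gamma=F^{n-1}\gamma'$, and cancelling $p^{n-1}F^{n-1}$ gives $F\xi=d\gamma'$.

Since $p\eta$ is exact, we likewise have $\eta=Fd\beta$ for some $\beta$. Write $\eta-p^{n-1}F^n\eta=d\alpha=FdV\alpha$. Cancelling $F$ gives $p^{n-1}F^nd\beta=d(\beta-V\alpha)$. By the first remark, $\eta=Fd\beta$ is exact. Then $p^{n-1}F^n\eta$ is exact, so $F\eta=d\gamma=FdV\gamma$ for some $\gamma$. Hence $\eta=dV\gamma$.
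\end{proof}

Let $C$ be a Cohen ring for a field $\kappa$ of $p$-rank $d$, and let $x_1,\dots,x_d\in C$ lift a $p$-basis. The module $\Omega_C$ of $p$-completed differentials is free on the $dx_i$.

\begin{proposition}\label{divisible}
Let $\Psi:C\to C$ be a ring map lifting the $p^n$th power map. Let $S_{r,i}\in C[1/p]$, for $r\in\Z$ and $1\le i\le d$, vanish for $r<0$ and satisfy
\[ S_{0,i}=x_i,\qquad dS_{r,i}\in\Omega_C,\qquad S_{r,i}-p^{-1}\Psi(S_{r-n,i})\in C. \]
Suppose that $\fF$ is a $d$-dimensional formal group law over $C$ with logarithm
\[ \lambda(t_1,\dots,t_d)=\sum_{r,i}dS_{r,i}\,\frac{t_i^{p^r}}{p^r}\ \in\ \Omega_C[1/p][[t]]. \]
Then $\fF$ is $p$-divisible.
\end{proposition}

\begin{proof}
Let $P=C[[t]]$. Its $p$-completed differentials are free on the $dx_i$ and $dt_i$. Regard $\lambda$ as a $1$-form with coefficients in $C[1/p][[t]]$, and put
\[ \eta=-d\lambda=\sum_{r,i}dS_{r,i}\wedge t_i^{p^r-1}dt_i. \]
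This form has coefficients in $P$. It is nondegenerate, being $\sum dx_i\wedge dt_i$ modulo $(t)$. Since $[p]^*\lambda=p\lambda$, we have $[p]^*\eta=p\eta$.

Choose a Frobenius lift $\varphi$ on $C$, and extend it to $P$ by $t_i\mapsto t_i^p$. If $f\in C[1/p]$ has $df\in\Omega_C$, then $\Psi f-\varphi^nf\in pC$. This follows from Taylor's formula in the $x_i$, because $\Psi\equiv\varphi^n$ modulo $p$ and $p^m/m!\in p\Z_p$ for $m\ge1$. So $c_{r,i}=S_{r,i}-p^{-1}\varphi^nS_{r-n,i}$ lies in $C$. Writing $F=p^{-2}\varphi^*$ on $2$-forms, we find
\begin{equation}\label{functional}
\eta-p^{n-1}F^n\eta=d\Big(\sum_{r,i}c_{r,i}\,t_i^{p^r-1}dt_i\Big).
\end{equation}

Let $\mathfrak q$ be a prime of $\kappa[[t]]$ containing the elements $[p]^*t_i$. Let $e$ be the dimension of $\kappa[[t]]/\mathfrak q$, and $L$ its fraction field. We must show that $e=0$. The lift $\varphi$ determines a map $\iota:P\to W(L)$ commuting with Frobenius. It induces a map from forms on $P$ to $W\Omega_L^*$ commuting with $d$ and $F$.

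The elements $\tau_i=\iota([p]^*t_i)$ lie in $VW(L)$, and $(VW(L))^m\subset p^{m-1}W(L)$. So $\tau_i^{p^r}/p^r$ lies in $W(L)$ and tends to zero. Therefore
\[ p\,\iota(\eta)=\iota([p]^*\eta)=-d\Big(\sum_{r,i}\frac{\tau_i^{p^r}}{p^r}\,\iota(dS_{r,i})\Big) \]
is exact. By \eqref{functional} and Lemma \ref{isotropy}, $\eta$ vanishes in $\Omega^2_L$.

By Noether normalization, $L$ has $p$-rank $d+e$. The dual of $\Omega_L^1$ is thus an isotropic subspace of dimension $d+e$ in a symplectic $L$-vector space of dimension $2d$. Hence $e=0$.
\end{proof}

\section{Background on homotopy theory}

\subsection{Exact rings and Morava \texorpdfstring{$E$}{E}-theory}
The \textbf{reduction} of a complex periodic $\Einf$ ring $A$ is the ring $\ol A=\pi_0A/I$, with its formal group of height exactly $n$. Call $A$ \textbf{exact} if it is even periodic and $p,v_1,\dots,v_{n-1}$ is a regular sequence on $\pi_0A$. A lift is then an exact ring whose reduction is identified with $(\kappa,\Gamma)$.

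We use the following standard facts \cite{HS}. Let $A$ be exact. A $K(n)$-local $A$-module $M$ is zero if $M/I$ is. An $A$-algebra $A'$ is exact if $\pi_*(A'/I)$ is even. For exact $A$-algebras $A'$ and $A''$, there is a K\"unneth spectral sequence
\[ \Tor^{\ol A}_*(\ol{A'},\ol{A''})[u^{\pm1}]\Rightarrow\pi_*((A'\otimes_AA'')/I). \]
Finally, the tensor product over $\Sph$ of two exact rings $A,A'$ is exact. Its reduction classifies isomorphisms between the two formal groups, and is ind-\'etale and faithfully flat over $\ol A\otimes\ol{A'}$.

\begin{thm}[{Goerss--Hopkins--Miller, Lurie \cite[Theorem 5.0.2]{Ell2}}]\label{GHM}
Let $\Gamma$ be a formal group law of height exactly $n$ over a perfect $\F_p$-algebra $P$. There is an exact ring $E(P,\Gamma)$ with reduction $(P,\Gamma)$. For every complex periodic $A$, the space $\Map(E(P,\Gamma),A)$ is discrete, and is the set of maps between the reductions.
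\end{thm}

\begin{lemma}\label{bar}
Let $R$ be a lift of a field $\kappa$, and $A$ an exact augmented $R$-algebra.
\begin{enumerate}
\item Suppose $\ol A$ is ind-smooth over $\kappa$, with cotangent space $Q$ at the augmentation. Then $\Sigma^2A$ is exact. Its reduction is a bicommutative Hopf algebra, with an exhaustive filtration whose associated graded is the divided power coalgebra on $Q$. Double suspension identifies $Q$ with its primitives.
\item Suppose $\kappa=k$ and $\ol A$ is a filtered colimit of finite local complete intersections, with $h_0(\ol A)=0$. Then $\Sigma A$ is exact. Its reduction has such a filtration, with $h_1(\ol A)$ in place of $Q$, and its primitives are naturally $h_1(\ol A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\Tor^{\ol A}(\kappa,\kappa)=\Lambda(Q)$. It is spanned by products of suspensions of elements of $\pi_0A$, which are permanent cycles. So $\pi_*\Sigma A$ is a completed exterior algebra over $\pi_*R$. The generators square to zero because it is torsion-free. The next K\"unneth spectral sequence is one of coalgebras. It starts from the divided power coalgebra on $Q$, and collapses because this is even.

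(2) By Tate's resolution \cite{Tate} and passage to the colimit, $\Tor^{\ol A}(k,k)$ is the divided power coalgebra on $\Tor_2=h_1(\ol A)$. This is even too.
\end{proof}

\subsection{Power operations}\label{operations}
A \textbf{free} $E$-algebra will mean one that is free on a set of classes of degree zero. A free algebra $P$ is exact and $\ol P$ is polynomial \cite{Strickland,Rezk}. The cofreeness theorem (\cite[Theorem 3.4]{BSY}, \cite{RezkCofree}) implies that reduction is a bijection
\begin{equation}\label{cofree}
\pi_0\Map_E(P,E)\cong\Hom_k(\ol P,k).
\end{equation}

Let $E_\F$ be the Morava $E$-theory of the Honda formal group over $\F_p$, with $\pi_0E_\F=\Z_p[[u_1,\dots,u_{n-1}]]$. For an exact $E_\F$-algebra $A$, put
\[ \wt A=\pi_0A/(u_1,\dots,u_{n-1}). \]
This is a $p$-complete, $p$-torsion-free ring lifting $\ol A$. Let $\wt\Gamma$ be the formal group over $\wt{E_\F}=\Z_p$, and let $\ol\Z_p$ be the ring of integers of $\ol\Q_p$. Each finite subgroup $J\subset\wt\Gamma(\ol\Z_p)$ gives a natural ring map
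\[ \psi_J:\pi_0A\to\ol\Z_p\otimes_{\Z_p}\wt A, \]
depending Galois-equivariantly on $J$. We need the following properties \cite{AHS,Rezk,RezkCofree}.

\begin{enumerate}
\item[(O1)] Let $\epsilon$ generate the reduced group $E_\F^0(S^2,*)$. Then $\psi_J(\epsilon)=e_J\epsilon$, where $e_J$ is the derivative of the isogeny with kernel $J$. Its valuation is the sum of the valuations of the nonzero points of $J$.
\item[(O2)] The isogeny $[p]$ gives a natural $\pi_0E_\F$-algebra endomorphism $\Psi$ of $\pi_0A$, hence of $\wt A$. It lifts the $p^n$th power map of $\ol A$, and $\Psi\epsilon=p\epsilon$. If $J\supset\wt\Gamma[p]$, then $\psi_J=(1\otimes\Psi)\psi_{pJ}$.
\item[(O3)] For $y\in\pi_0A$, the series $\exp\big(\sum_J\psi_J(y)\,t^{|J|}/|J|\big)$ has coefficients in $\wt A$.
\end{enumerate}

Property (O3) is Ganter's formula \cite{Ganter}. The coefficient of $t^m$ is obtained from the total power operation on $y$, an element of $E_\F^0(B\Sigma_m)\otimes\pi_0A$, by integrating over $B\Sigma_m$. Indeed, the integral is $1/m!$ times the sum of the values of the character at all maps $\Z_p^n\to\Sigma_m$, and each value is a product of one $\psi_J(y)$ for each orbit.

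\subsection{Profinite spaces}
Let $\Fin$ be the $\infty$-category of $n$-truncated $\pi$-finite spaces whose homotopy groups in positive degrees are $p$-groups. Higher groups are the group objects of $\Pro(\Fin)$. By the theory of profinite classifying spaces and the profinite Whitehead theorem \cite[Appendix E]{SAG}, each is a cofiltered limit of group objects of $\Fin$. If $Y$ is an $(n-1)$-truncated higher group, then its classifying space $\mathrm BY$ lies in $\Pro(\Fin)$, and $\Omega\mathrm BY=Y$.

For $Z\in\Fin$ we use the following results.
\begin{enumerate}
\item[(F1)] We have $A^Z=A\otimes\Sph^Z$, and $\Sph^Z$ is dualizable. The functor $Z\mapsto\Sph^Z$ takes finite limits to colimits. Local $A^Z$-modules are equivalent to local systems of local $A$-modules on $Z$ (\cite[\S5]{HL}, \cite[Theorem B]{BCSY}).
\item[(F2)] For $1\le j\le n$, the ring $E^{K(\Z/p^a,j)}$ is exact and finite free over $E$. The spectrum of its reduction is the $p^a$-torsion of $\Lambda^j\Gamma$, a connected $p$-divisible group of dimension $\binom{n-1}{j-1}$ \cite{RW,HL}. Also $E^{K(\Z/p,n)}\simeq E[\Z/p]$ \cite[Corollary 5.3.26]{HL}.
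\item[(F3)] The ring $\pi_*(E^Z)[1/p]$ is even and finite \'etale over $\pi_*E[1/p]$. Its geometric fibers are naturally the sets $[(S^1)^n,Z]$ of free homotopy classes \cite{HKR,Ell3}.
\end{enumerate}

\section{Cochains on higher groups}

\subsection{The shape of a ring}
For $Y=\{Y_a\}\in\Pro(\Fin)$, put $C(Y;A)=\colim A^{Y_a}$ and $\ul Y=\Spec C(Y;\Sph)$. By (F1), the functor $Y\mapsto\ul Y$ preserves limits. It has a left adjoint $\Sh$, the \textbf{shape}, characterized by $\Map(\Sh A,Z)=\Map(\Sph^Z,A)$ for $Z\in\Fin$. A \textbf{cochain algebra} is an $E$-algebra of the form $C(Y;E)$.

\begin{proposition}\label{shape}
For $Z\in\Fin$, the $E$-algebra $E^Z$ is compact and $\Map_E(E^Z,E)=Z$. Consequently $\Sh$ takes filtered colimits of $E$-algebras to limits, and $\Sh C(Y;E)=Y$.
\end{proposition}

\begin{proof}
We first show that $E[\Z/p]$ is compact. Choose a finite pointed space $U$ of type $n+1$ which is $(m-1)$-connected, with $H_m(U;\F_p)\ne0$, for some $m\ge2$. For an $\mathcal E_{m+1}$-algebra $R$ in $E$-modules, put
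\[ \Phi(R)=\Map_*(U,\mathrm B^mGL_1R)=\Map_{\mathcal E_m}(\Omega^mU,GL_1R). \]
This functor preserves limits and unlocalized filtered colimits. Its values are loop spaces, and $\Omega^m\Phi(R)=\Map_*(U,GL_1R)$ is contractible because $U$ is $E$-acyclic. So $\Phi(R)$ is $(m-1)$-truncated.

By Burklund \cite{Burklund}, there is a finite spectrum $M$ of type $n$ with an $\mathcal E_{m+1}$ ring structure. A local $R$ is the limit of the semicosimplicial $\mathcal E_{m+1}$-algebra $R\otimes M^{\otimes\bullet+1}$, as one checks after tensoring with $M$. Each functor $R\mapsto R\otimes M^{\otimes s+1}$ turns local filtered colimits into unlocalized ones. Totalizations of uniformly truncated spaces commute with filtered colimits. Hence $\Phi$ preserves local filtered colimits.

For $\Einf$ algebras $R$, the space $\Phi(R)$ underlies the truncated connective spectrum $\phi(R)=\tau_{\ge0}\hom(\Sigma^{\infty-m}U,gl_1R)$. Now $H\F_p$ is a retract of the ordinary smash product $H\F_p\wedge\Sigma^{\infty-m}U$. So $\Map_E(E[\Z/p],R)=\Map(H\F_p,gl_1R)$ is a natural retract of $\Map(H\F_p,\phi(R))$. This preserves filtered colimits, since $H\F_p$ has finite skeleta.

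By (F1) and (F2), $E^{K(\Z/p,j)}$ is compact for $0\le j\le n$. The case $j=0$ shows that idempotents commute with filtered colimits, so finite products of compact algebras are compact. We may thus assume that $Z$ is connected. Choose a map $Z\to Z'$ to a smaller connected object of $\Fin$, with fiber $K(\Z/p,j)$. By induction, it suffices to show that $E^Z$ is compact over $E^{Z'}$.

Base change along the base point $E^{Z'}\to E$ is conservative and preserves limits, by (F1). So any $E^{Z'}$-algebra $R$ is the totalization of its base change $R^\bullet$ along the \v Cech nerve of this map. The functor $\Map_{E^{Z'}}(E^Z,-)$ is $n$-truncated by (F1). On $R^s$ it equals $\Map_E(E^{K(\Z/p,j)},R^s)$. Compactness follows.

Finally, let $Z$ be connected and let $x:E^Z\to E$ be a map of $E$-algebras. The algebra $E\otimes_{E^Z}E$ formed from $x$ and the base point is compact and nonzero. By the chromatic Nullstellensatz \cite[Theorem A]{BSY}, every such algebra maps to $E$. So $\Map_E(E^Z,E)$ is connected. Its loop space is $\Map_E(E^{\Omega Z},E)$, and we conclude by induction on the truncation level.
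\end{proof}

\begin{corollary}\label{fiberwise}
Let $\pi$ be a profinite set and $A$ a $C(\pi;E)$-algebra. If every fiber $A_g$, for $g\in\pi$, is a cochain algebra, then so is $A$. The fiber of $\Sh A\to\pi$ at $g$ is $\Sh A_g$.
\end{corollary}

\begin{proof}
The ring $A_g$ is the filtered colimit of the factors of $A$ given by clopen neighborhoods of $g$. This proves the last claim. So $C(\Sh A;E)\to A$ is an equivalence on fibers. Modulo $I$, the homotopy groups of its cofiber are sheaves on $\pi$ with zero stalks.
\end{proof}

\begin{proposition}\label{nil}
Let $H$ be an exact augmented $E$-algebra with $\ol H$ of the form \eqref{semiperfect}. Suppose that $\Sigma H=C(Y;E)$ with $Y$ $(n-1)$-truncated. Then $Y$ is a higher group, $\Sh H=\mathrm BY$, and $C(\mathrm BY;E)\to H$ induces an equivalence on suspensions.
\end{proposition}

\begin{proof}
The \v Cech nerve of $H\to E$ is $(\Sigma H)^{\otimes\bullet}=C(Y^\bullet;E)$. By Proposition \ref{shape} and (F1), it suffices to show that each functor $\Phi=\Map_E(E^Z,-)$ satisfies descent along $H\to E$. The functor $\Phi$ preserves limits and filtered colimits. It also inverts square-zero extensions: the cotangent complex of $E^Z$ vanishes, because $\Map(S^m,Z)=Z$ for $m>n$.

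Let $N$ be the unlocalized spherical monoid algebra on $y_1^{1/p^\infty},\dots,y_e^{1/p^\infty}$. Then $E\otimes N=E(P,\Gamma)$, where $P=k[y^{1/p^\infty}]$. Theorem \ref{GHM} gives a map $E\otimes N\to H$ lifting the quotient map. For $\varepsilon\in2^\Z$, let $N_\varepsilon$ be the quotient of $N$ by the monomials having some exponent $\ge\varepsilon$. Put $H_\varepsilon=H\otimes_NN_\varepsilon$.

In one variable, $N_{2\varepsilon}\to N_\varepsilon$ is a square-zero extension. To see this, grade by the exponent and discard weights $\ge2\varepsilon$. The fiber then has zero tensor square. So $N_\varepsilon\otimes_{N_{2\varepsilon}}N_\varepsilon$ is a trivial square-zero extension of $N_\varepsilon$, and the pushout square defining it is a pullback. In $e$ variables we get a composite of $e$ square-zero extensions.

Since $y_i\in I\pi_0H$, we have $H=\lim_{\varepsilon\to\infty}H_\varepsilon$. Therefore
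\[ \Phi(H)=\Phi(\Lambda),\qquad\text{where }\Lambda=\colim_{\varepsilon\to0}H_\varepsilon=H\otimes_{E\otimes N}E. \]
The map $E\otimes N\to E$ is idempotent, as $k\otimes^{\mathbb L}_Pk=k$. So $H\to E$ and $\Lambda\to E$ have the same \v Cech nerve. It remains to see that $\Lambda$ is the totalization of this nerve. For this it suffices that $\Lambda$ lie in the thick subcategory of $\Lambda$-modules generated by $E$.

The ring $\pi_0H$ is resolved over $\pi_0(E\otimes N)$ by the Koszul complex on lifts of the $y_i$. So $\pi_*\Lambda$ is an exterior algebra over $\pi_*E$ on $e$ classes of degree one. Let $\mathfrak a$ be its augmentation ideal. Each $\mathfrak a^i$ has a linear free resolution, so $\Ext_{\pi_*\Lambda}(\mathfrak a^i,\pi_*E)$ is concentrated in total degrees of one parity. If a $\Lambda$-module has homotopy $\mathfrak a^i$, then $\mathfrak a^i\to\mathfrak a^i/\mathfrak a^{i+1}$ is therefore realized by a map to a finite sum of shifts of $E$. The fiber has homotopy $\mathfrak a^{i+1}$. Starting from $\Lambda$, we reach zero in $e+1$ steps.
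\end{proof}

\subsection{The group scheme of a higher group}
For homotopy commutative groups, the following evenness statement goes back to \cite{HRW}.

\begin{proposition}\label{even}
Let $G$ be a higher group. Then $C(G;E)$ is exact. Suppose that $G$ is connected, with $\pi_jG\cong\Z_p^{r_j}$. Then $N=\Spec\ol{C(G;E)}$ is an iterated extension of the groups $(T_p\Lambda^j\Gamma)^{r_j}$. In particular $N$ is pro-infinitesimal, $h_0(N)=0$, and $\dim h_1(N)=\sum r_j\binom{n-1}{j-1}$.
\end{proposition}

\begin{proof}
Let $G\in\Fin$ be a connected group with lowest homotopy group $\pi=\pi_jG$. Let $G'$ be the fiber of $G\to K(\pi,j)$. Put $R=E^{K(\pi,j)}$ and $A=E^G$. We claim that $M=\pi_0(A/I)\oplus\pi_1(A/I)$ is a free $\ol R$-module.

Granting this, (F1) gives $\pi_*(A/I)\otimes_{\ol R}k=\pi_*(E^{G'}/I)$. By induction on the number of nonzero homotopy groups, $A$ is exact, and $G'\to G\to K(\pi,j)$ gives a short exact sequence of group schemes. The proposition follows from (F2) on passing to limits.

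We first show that $M$ is faithful. The quotient $E_W=E/(u_1,\dots,u_{n-1})$ admits an associative $E$-algebra structure. Its coefficients form a graded principal ideal domain, so it has a K\"unneth isomorphism modulo torsion. Hence $T=\pi_0(A\otimes_EE_W)/(\text{torsion})$ is a Hopf order in the commutative \'etale Hopf algebra given by (F3). It is local because $G$ is connected. We get a homomorphism
\[ f:\Spec T\to\Spec(\pi_0R\otimes_{\pi_0E}W) \]
of connected finite flat group schemes over $W$.

The suspension of a torus is a wedge of spheres and $G$ is a loop space, so $[(S^1)^n,G]\to H^j((S^1)^n;\pi)$ is onto. By (F3), $f$ is surjective on generic fibers. Divide its source by the flat closure of its generic kernel. The result is a map of connected commutative finite flat group schemes over $W$ which is an isomorphism on generic fibers. Such a map is an isomorphism, by Raynaud \cite{Raynaud} for odd $p$ and Fontaine \cite{Fontaine} for $p=2$. So $f$ is faithfully flat, and $\ol R\to T/p$ is injective. This map factors through $\pi_0(A\otimes_EE_W)/p\subset\pi_0(A/I)$. Hence $M$ is faithful.

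We finish with an argument of Nichols and Zoeller \cite{NZ}. The shear map of $G\times G$ shows that $M\otimes_kM$, with the diagonal action of the Hopf algebra $\ol R$, is a sum of $\dim M$ copies of $M$. Write $M$ as the sum of a free module and a module $M'$ with no free summand. Since $\ol R$ is a local Frobenius algebra and $M$ is faithful, $\dim M'<\dim M$. The non-free part of $M\otimes M$ has dimension $\dim M\cdot\dim M'$. It also has dimension at most $(\dim M')^2$. So $M'=0$.
\end{proof}

By flat descent along $A\to A\otimes E$, the ring $C(G;A)$ is exact for every exact $A$. Its reduction is flat over $\ol A$ and commutes with base change. Apply this to localized periodic complex cobordism and its tensor powers. We get an affine group scheme over the moduli stack of formal groups of height exactly $n$. We define $G_\Gamma$ to be its pullback along $\Gamma$. If $A$ is exact with formal group $\Gamma$ over $\ol A$, then $G_\Gamma=\Spec\ol{C(G;A)}$.

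\subsection{Fixed points}

\begin{lemma}\label{quotient}
Let $\Gamma$ be defined over a field $\kappa$ with algebraic closure $k$. Let $\mathbf G$ and $N$ be as in one of these two cases.
\begin{enumerate}
\item $\mathbf G=\ul G$ for a higher group $G$, and $N=G_\Gamma$.
\item $\Gamma$ is defined over a perfect subfield $k_0\subset\kappa$, $\mathbf G=\Spec A$ is a group object over $\Spec E(k_0,\Gamma)$ with $A$ exact, and $N=\Spec(\ol A\otimes_{k_0}\kappa)$.
\end{enumerate}
Then an $N$-torsor structure on $\Spec k\to\Spec\kappa$ lifts to an action of $\mathbf G$ on $\Spec E$, uniquely up to contractible choice. If $\Spec A^\bullet$ is the action groupoid, then $B=\Tot A^\bullet$ is a lift of $(\kappa,\Gamma)$, and $A^\bullet$ is the \v Cech nerve of $B\to E$.
\end{lemma}

In case (1) we write $B=E^{hG}$.

\begin{proof}
By Theorem \ref{GHM}, the presheaf of endomorphisms of $\Spec E$ takes values in sets. So an action is just a map $\mathbf G\times\Spec E\to\Spec E$ satisfying the usual identities, and it can be specified and checked on reductions. The required isomorphism of formal groups comes from the fact that $\Gamma$ and the action are defined over $\kappa$.

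Each $A^s$ is exact, and $\ol{A^\bullet}$ is the Amitsur complex of $\kappa\to k$. The cosimplicial modules $I^a\pi_{2t}A^\bullet/I^{a+1}\pi_{2t}A^\bullet$ are descent data over it. So they have no higher cohomology, and they descend to $\kappa$. It follows that $B$ is even periodic, and that $\pi_*B\subset\pi_*E$ is the equalizer of the two coface maps. Moreover, $\pi_0B$ is complete for a filtration whose associated graded is a $\kappa$-form of the polynomial ring $\mathrm{gr}_I\pi_0E$. So $B$ is exact with $\ol B=\kappa$, and its formal group is $\Gamma$ by descent. The map from the \v Cech nerve of $B\to E$ to $A^\bullet$ is an isomorphism on reductions.
\end{proof}

\section{The \texorpdfstring{$E$}{E}-theory of a lift}

\subsection{Maps to Morava \texorpdfstring{$E$}{E}-theory}

\begin{proposition}\label{hensel}
Let $A$ be an exact $E$-algebra and $x:\ol A\to k$ a $k$-point. Let $X$ be the space of $E$-algebra maps $A\to E$ reducing to $x$. If $h_i(\ol A)=0$ for $i>1$, then $X$ is nonempty. If also $h_1(\ol A)=0$, then $X$ is simply connected.
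\end{proposition}

\begin{proof}
Let $P$ be an augmented free algebra, and write $Q(P)$ for the cotangent space of $\ol P$. By periodicity, $\Sigma^2P$ is again free. Put $N=\Spec\ol{\Sigma^2P}$, a commutative group scheme. By \eqref{cofree}, $\pi_2\Map_E(P,E)=N(k)$. This is a product of copies of $\pi_2E$, so it is $p$-complete and torsion-free.

By Lemma \ref{bar}, $N$ is unipotent, its Verschiebung $V$ is a closed immersion, and $\Hom(N,\G_a)=Q(P)$. Thus $Q(P)$ is a module over the twisted polynomial ring $k[F]$, and $N/VN$ is the spectrum of its restricted enveloping algebra \cite[IV, \S3]{DG}. This has two consequences, both natural in $P$.
\begin{enumerate}
\item[(a)] $N(k)/p=(N/VN)(k)=\Hom_{k[F]}(Q(P),k)$. Here we use that taking $k$-points is exact on affine group schemes, as $k$ is algebraically closed. For the same reason $k$ is a divisible, hence injective, $k[F]$-module.
\item[(b)] The co-Lie complex of $N=\lim N/V^iN$ is $Q(\Sigma^2P)$. It has an exhaustive increasing filtration by Frobenius twists of the co-Lie complex of $N/VN$, which is the cone of $F:Q(P)^{(p)}\to Q(P)$.
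\end{enumerate}
Now let $P_\bullet$ be a simplicial object in the homotopy category of augmented free algebras, with $\pi_sQ(P_\bullet)=0$ for $s>a$. By (a) and $p$-completeness, $\pi^s\pi_2\Map_E(P_\bullet,E)=0$ for $s>a$. By (b), $\pi_sQ(\Sigma^2P_\bullet)=0$ for $s>a+1$. By induction,
\begin{equation}\label{line}
\pi^s\pi_{2t}\Map_E(P_\bullet,E)=0\qquad\text{for }t\ge1\text{ and }s\ge t+a.
\end{equation}

Choose a simplicial resolution $P_\bullet\to A$ by free algebras, such that each $P_s$ surjects on the homotopy groups of its matching object. These matching objects are even by induction, so generators of degree zero suffice. Then $\pi_*P_\bullet$ resolves $\pi_*A$. By exactness, $\ol P_\bullet$ resolves $\ol A$.

By \eqref{cofree}, $x$ picks out one component $X^s$ of each $\Map_E(P_s,E)$, and $X=\Tot X^\bullet$. The $X^s$ have only even homotopy groups. In particular they are simply connected, so $P_\bullet$ is a simplicial object in the homotopy category of augmented algebras. It has $\pi_sQ(P_\bullet)=h_s(\ol A)$.

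The obstructions to a point of $\Tot X^\bullet$ lie in $\pi^{2t+1}\pi_{2t}$. The groups contributing to its $\pi_0$ and $\pi_1$ are $\pi^{2t}\pi_{2t}$ and $\pi^{2t-1}\pi_{2t}$ \cite{Bousfield}. By \eqref{line}, the obstructions vanish when $a=1$, and all of these groups vanish when $a=0$. The vanishing line also ensures convergence.
\end{proof}

Let $B$ be a lift of $(\kappa,\Gamma)$, and let $k=\ol\kappa$. A \textbf{pointing} of $B$ is a map $B\to E$ that reduces to the inclusion $(\kappa,\Gamma)\to(k,\Gamma)$.

\begin{corollary}\label{pointing}
The space of pointings of a lift is nonempty and simply connected.
\end{corollary}

\begin{proof}
The reduction of $E\otimes B$ is ind-\'etale over $k\otimes_{\F_p}\kappa$, hence ind-smooth over $k$.
\end{proof}

\subsection{Suspensions and \texorpdfstring{$p$}{p}-divisible groups}
For the rest of this section, $\kappa$ is separably closed of finite $p$-rank. Then $\Gamma$ is isomorphic to the Honda formal group, and we work with $E_\F$-algebras. For a pointed lift $B$, put $H(B)=E\otimes_BE$, an augmented $E$-algebra through the left factor. It is exact, and its reduction $k\otimes_\kappa k$ has the form \eqref{semiperfect}.

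\begin{definition}
An exact augmented $E$-algebra $H$ is \textbf{geometric} if $\ol H$ has the form \eqref{semiperfect} and, for some algebraically closed $k'\supset k$, the base change $H\otimes_EE(k',\Gamma)$ has the form $H(B)$. Here $B$ is a pointed lift of a separably closed field of finite $p$-rank with algebraic closure $k'$.
\end{definition}

For such an $H$, the $p$-completion of $L_{\wt H/W}\otimes_{\wt H}W$ is a finite free $W$-module $\ell(H)$ placed in degree one. It commutes with extension of $k$, and $\Psi$ acts on it $\sigma^n$-linearly. It vanishes only if $H=E$. For $H(B)$, the ring $C=\wt B$ is a Cohen ring, and the transitivity triangle gives
\begin{equation}\label{ell}
\ell(H(B))=\Omega_C\otimes_CW.
\end{equation}

\begin{proposition}\label{suspension}
Let $H$ be geometric. Then $\Sigma H$ is exact, and $\wt{\Sigma H}$ is the $p$-completed ring of functions on $T_p\G$, for a $p$-divisible group $\G$ over $W$ with connected dual $\fF$. The slopes of $\Psi$ on $\Lie\fF$ are its slopes on $\ell(H)$, decreased by $1$.
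\end{proposition}

\begin{proof}
By Lemma \ref{bar}(2), $\Sigma H$ is exact. If $\wt{\Sigma H}$ is cocommutative, the same lemma shows that its dual is a power series ring, so it defines a formal Lie group $\fF$. We must prove cocommutativity, the $p$-divisibility of $\fF$, and the claim about slopes. All three can be checked after extending $k$. So assume $H=H(B)$.

Let $T=S^2\otimes B$, the tensor of $B$ with the space $S^2$ in $E_\F$-algebras. It is the double suspension of the augmented $B$-algebra $B\otimes_{E_\F}B$. We claim that $\Sigma H=E\otimes_BT$. Put $A=E\otimes_{E_\F}B$ and $A'=E\otimes_{E_\F}E$. Then $H=E\otimes_AA'$, so $\Sigma A=H\otimes_{A'}E$. Since $\ol{A'}=k\otimes_{\F_p}k$ is perfect, $\Sigma A'=E$. Hence $\Sigma H=\Sigma^2A=E\otimes_BT$.

The universal map $B\to T^{S^2}$ has the form $x\mapsto x+\delta(x)\epsilon$ on $\pi_0$. The derivation $\delta$ sends $x$ to the double suspension of $1\otimes x-x\otimes1$, so it takes primitive values. By Lemma \ref{bar}(1), it induces a map $\Omega_C\to\wt T$ that identifies $\Omega_\kappa$ with the primitives of $\ol T$. We regard this map as an inclusion. Its cokernel is torsion-free. Naturality of power operations, with (O1) and (O2), gives
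\begin{equation}\label{psi delta}
\psi_J(\delta x)=e_J^{-1}\,\delta(\psi_Jx),\qquad\Psi(\delta x)=p^{-1}\,\delta(\Psi x).
\end{equation}

Let $x_1,\dots,x_d\in\pi_0B$ lift a $p$-basis, and put
\[ S_{r,i}=\sum_{|J|=p^r}e_J^{-1}\psi_J(x_i). \]
By Galois invariance this lies in $C[1/p]$. By \eqref{psi delta}, $dS_{r,i}=\sum_{|J|=p^r}\psi_J(\delta x_i)$ lies in $\wt T$, hence in $\Omega_C$. By (O3), the series
\[ g(t_1,\dots,t_d)=\exp\Big(\sum_{r,i}dS_{r,i}\,\frac{t_i^{p^r}}{p^r}\Big) \]
has coefficients in $\wt T$. It is grouplike, so it defines a ring map from the dual of $\wt T$ to $C[[t]]$. Modulo $p$, this is a map of complete local rings which is bijective on cotangent spaces and has regular target. So it is an isomorphism. Thus $\wt T$ is dual to a formal group law over $C$ with logarithm $\log g$. Its Lie algebra is $\Omega_C$, so the claim about slopes follows from \eqref{ell} and \eqref{psi delta}.

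It remains to check the congruence in Proposition \ref{divisible}. By (O2), the subgroups $J\supset\wt\Gamma[p]$ contribute exactly $p^{-1}\Psi(S_{r-n,i})$ to $S_{r,i}$. Any other $J$ embeds in $(\Q_p/\Z_p)^{n-1}$. A point of $\wt\Gamma$ of exact order $p^a$ has valuation $1/((p^n-1)p^{n(a-1)})$. So for these $J$, (O1) gives
\[ v(e_J)\le\sum_{a\ge1}\frac{p^{(n-1)a}-p^{(n-1)(a-1)}}{(p^n-1)p^{n(a-1)}}=\frac{p^n-p}{(p^n-1)(p-1)}<1. \]
Their total contribution lies in $C[1/p]$ and has valuation greater than $-1$. So it lies in $C$, as required.
\end{proof}

Let $(\Sigma H)^0$ be the localization of $\Sigma H$ at all idempotents with augmentation $1$. Its spectrum is the identity component of the group object $\Spec\Sigma H$.

\begin{lemma}\label{next}
If $H$ is geometric, then so is $(\Sigma H)^0$, and $\ell((\Sigma H)^0)=\omega_\G$ compatibly with $\Psi$.
\end{lemma}

\begin{proof}
The reduction of $(\Sigma H)^0$ is $\sO(T_p\G_k^0)$. Write $\G^0_k=\Spf k[[y]]$, and let $\kappa'$ be a separable closure of the fraction field of $k[[y]]$. It has finite $p$-rank. By \eqref{tate torsor}, $\Spec\ol{\kappa'}\to\Spec\kappa'$ is a $T_p\G^0_k$-torsor. Lemma \ref{quotient}(2) gives a pointed lift $B'$ of $\kappa'$ for which $H(B')$ is the base change of $(\Sigma H)^0$.

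The co-Lie complex of $\G[p^a]$ is the cone of $p^a$ on $\omega_\G$. The $p$-completed colimit of these is $\omega_\G$ in degree one, naturally in $\G$.
\end{proof}

\subsection{Delooping}

\begin{proposition}\label{deloop}
Let $H$ be geometric. Suppose that $\Sigma H=C(Y;E)$, where $Y$ is $(n-1)$-truncated and all $\pi_jY$, for $j\ge0$, are finite free $\Z_p$-modules. Then $H=C(\mathrm BY;E)$.
\end{proposition}

\begin{proof}
Proposition \ref{nil} gives a map $c:C(\mathrm BY;E)\to H$, compatible with extension of $k$. So we may assume that $H=H(B)$. Let $X_\bullet$ be the \v Cech nerve of $\Spec E\to\Spec B$. Through any of its vertices, $X_m$ is the spectrum of the $m$-fold tensor power of $H$ over $E$. Proposition \ref{nil} applies to these tensor powers, and gives $\Sh X_m=(\mathrm BY)^m$. Thus $\Sh X_\bullet$ is the nerve of a higher group $G$ with underlying space $\mathrm BY$.

The reduction of the unit map $X_\bullet\to\ul{G}^\bullet\times\Spec B$ is a $1$-cocycle
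\[ \Spec(k\otimes_\kappa k)\to G_\Gamma. \]
This cocycle defines a $G_\Gamma$-torsor $\Spec R$ over $\kappa$ with a point $R\to k$. The reduction of $c$ is then the induced map $k\otimes_\kappa R\to k\otimes_\kappa k$.

Both of these rings have $h_i=0$ for $i\ne1$, the first by Proposition \ref{even}. Since $c$ induces an equivalence on suspensions, Lemma \ref{bar}(2) shows that it is bijective on $h_1$. So $L_{R/\kappa}\otimes_Rk\to L_{k/\kappa}$ is an equivalence, and hence $L_{R/\F_p}\otimes_Rk\simeq L_{k/\F_p}=0$. By Lemma \ref{criterion}, $R=k$. So $c$ is an equivalence.
\end{proof}

\begin{thm}\label{cochains}
Every geometric algebra is $C(Y;E)$ for a connected $Y\in\Pro(\Fin)$ whose homotopy groups are finite free $\Z_p$-modules.
\end{thm}

\begin{proof}
Put $H_0=H$ and $H_{j+1}=(\Sigma H_j)^0$. These are geometric by Lemma \ref{next}. Let $s_j$ be the largest slope of $\Psi$ on $\ell(H_j)$, with $s_j=-\infty$ if $H_j=E$. The operation $\Psi$ on $\wt{\Sigma H_j}$ is a semilinear Hopf algebra map lifting the $p^n$th power map, so Lemma \ref{slopes} applies. With Proposition \ref{suspension} and Lemma \ref{next}, it gives
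\[ s_1<n,\qquad s_{j+1}\le s_j-1,\qquad s_j\ge1\text{ unless }H_j=E. \]
Hence $H_n=E$.

We show by descending induction that the theorem holds for $H_j$, with an $(n-j)$-truncated space. Suppose it holds for $H_{j+1}$. The components of $\Spec\Sigma H_j$ form the finite free $\Z_p$-module $\pi=T_p\G(k)$. Each element of $\pi$ lifts to a map $\Sigma H_j\to E$, by Proposition \ref{hensel}. Translation by this point identifies the corresponding fiber of $\Sigma H_j$ with $H_{j+1}$. By Corollary \ref{fiberwise}, $\Sigma H_j$ is the cochain algebra of an $(n-j-1)$-truncated group whose homotopy groups are finite free. Now apply Proposition \ref{deloop}.
\end{proof}

\section{Galois structures and \texorpdfstring{$\Einf$}{E-infinity} structures}

\subsection{The classification}
Now $\kappa$ is any field of finite $p$-rank $d$, with separable closure $\kappa^s$ and algebraic closure $k$. Galois structures on $(\kappa,\Gamma)$ form a space, in which paths are equivalences of higher groups compatible with the actions on $\Spec k$.

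\begin{thm}\label{classification}
The construction $G\mapsto(E^{hG}\to E)$ is an equivalence from the space of Galois structures on $(\kappa,\Gamma)$ to the space of pointed lifts. It induces a bijection between equivalence classes of Galois structures and of lifts. Moreover:
\begin{enumerate}
\item $\pi_0G\cong\Gal(\kappa^s/\kappa)$, and $\pi_jG\cong\Z_p^{r_j}$ for $1\le j\le n$, with $\sum r_j\binom{n-1}{j-1}=d$;
\item the space of pointings of $E^{hG}$ is the classifying space of the underlying group of $G^0$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $x:B\to E$ be a pointed lift. We first show that $E\otimes_BE$ is a cochain algebra. \'Etale extensions lift uniquely to $\Einf$ rings \cite[\S7.5]{HA}. So there is a lift $B^s$ of $\kappa^s$ with an action of $\Gal=\Gal(\kappa^s/\kappa)$ over $B$, and $x$ extends to $B^s$. The ring $E\otimes_BE$ is an algebra over $E\otimes_BB^s=C(\Gal;E)$. Its fiber at $g$ is $E\otimes_{B^s}E$, formed using $xg$ on the left and $x$ on the right.

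The element $g$ also acts on $E$, and $xg\simeq gx$ by Corollary \ref{pointing}. So this fiber is the base change of $H(B^s)$ along $g:E\to E$. It is a cochain algebra by Theorem \ref{cochains}. By Corollary \ref{fiberwise}, so is $E\otimes_BE$.

Let $X_\bullet$ be the \v Cech nerve of $\Spec E\to\Spec B$. Through each of its vertices, $X_m$ is now the spectrum of a cochain algebra. By Proposition \ref{shape}, $\Sh X_\bullet$ is the nerve of a higher group $G$, and the unit $X_\bullet\to\ul G^\bullet$ exhibits $X_\bullet$ as an action groupoid. On reductions, this action makes $\Spec k$ a $G_\Gamma$-torsor over $\kappa$. We have attached a Galois structure to $(B,x)$, functorially.

The two constructions are inverse. On one side, the action just found is the unique lift of its reduction. The map $B\to E^{hG}$ is an isomorphism on reductions, so it is an equivalence. On the other side, start from a Galois structure. By Lemma \ref{quotient}, the \v Cech nerve of $E^{hG}\to E$ is the action groupoid $\ul G^\bullet\times\Spec E$. By Proposition \ref{shape}, its projection to $\ul G^\bullet$ identifies its shape with $G^\bullet$. This proves the equivalence. By Corollary \ref{pointing}, forgetting the pointing is bijective on equivalence classes.

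The group $\pi_0G$ is the group of components of $\Spec(k\otimes_\kappa k)$, which is $\Gal$. Also $G^0=\Sh H(B^s)$, and $h_1(k\otimes_{\kappa^s}k)$ has dimension $d$. So (1) follows from Theorem \ref{cochains} and Proposition \ref{even}.

For (2), apply $\Map(\Spec E,-)$ to $X_\bullet$. This gives the \v Cech nerve of $\Map(E,E)\to\Map(B,E)$, whose source is discrete. The automorphism group of the object $\mathrm{id}_E$ in this groupoid is $\Omega_x\Map(B,E)$. The map $X_\bullet\to\ul G^\bullet$ identifies it with $\Map_E(C(G^0;E),E)$, the underlying group of $G^0$. Since the space of pointings is connected, (2) follows.
\end{proof}

\begin{thm}\label{realization}
Suppose that $\kappa$ is separably closed. Let $G$ be a connected higher group with $\pi_jG\cong\Z_p^{r_j}$ and $\sum r_j\binom{n-1}{j-1}=d$. Then $G$ is the group of some lift of $(\kappa,\Gamma)$.
\end{thm}

\begin{proof}
We may take $\Gamma$ to be the Honda formal group, so that $G_\Gamma$ is defined over $\F_p$. By Proposition \ref{even}, it satisfies the hypotheses of Lemma \ref{versal}. That lemma gives a Galois structure.
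\end{proof}

\subsection{Applications}
The group scheme $G_\Gamma$ depends only on the $H$-space underlying $G$, whereas the lift remembers the whole loop structure.

\begin{corollary}\label{hidden}
Let $n\ge4$, and let $\kappa$ be separably closed of $p$-rank $1+\binom{n-1}{3}$. There are pointed lifts $B$ and $B'$ of $(\kappa,\Gamma)$ such that $\pi_*B=\pi_*B'$ as subrings of $\pi_*E$, but $B$ and $B'$ are inequivalent as $\Einf$ rings. In particular, they have the same power operations.
\end{corollary}

\begin{proof}
Let $X=K(\Z,2)\times K(\Z,5)$, and let $X'$ be the fiber of the cubing map $K(\Z,2)\to K(\Z,6)$. The inclusion of $\mathbb{CP}^2$ in $K(\Z,2)$ lifts to $X'$. By Stasheff's criterion \cite{Stasheff}, the resulting map $S^1\to\Omega X'$ is an $H$-map. Combining it with the looped action of $K(\Z,5)$ on $X'$ gives an equivalence of $H$-spaces $\Omega X\simeq\Omega X'$.

Let $G$ and $G'$ be the $p$-profinite completions of $\Omega X$ and $\Omega X'$. They are higher groups since $n\ge4$, and the equivalence gives $G_\Gamma\cong G'_\Gamma$. Choose a Galois structure for $G$ by Theorem \ref{realization}, and use the same action for $G'$. By Theorem \ref{GHM}, the two coactions $E\to C(G;E)\simeq C(G';E)$ agree. So $B=E^{hG}$ and $B'=E^{hG'}$ have the same coefficient ring inside $\pi_*E$. The power operations of both, as $E_\F$-algebras, are restricted from $E$.

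An equivalence $B\simeq B'$ would carry pointings to pointings, up to an automorphism of $E$. By Theorem \ref{classification}(2), the $p$-completions of $X$ and $X'$ would then be equivalent. But the generator of $H^2(-;\F_p)$ has nonzero cube for $X$ and zero cube for $X'$.
\end{proof}

Finally, we return to the question of \cite{VK}.

\begin{corollary}\label{exotic}
Let $E_{n+1}$ be a Morava $E$-theory of height $n+1$ over a finite field. For all $p$ and all $n\ge1$, the ring spectrum $L_{K(n)}E_{n+1}$ has infinitely many inequivalent $\Einf$ structures.
\end{corollary}

\begin{proof}
Here $\kappa=\F_q((u))$. Over $\kappa^s$, the group $T_p\Lambda^n\Gamma$ is isomorphic to $\lim\mu_{p^a}$. For $m$ prime to $p$, extracting all $p$-power roots of $1+u^m$ makes $\Spec k\to\Spec\kappa^s$ a torsor under this group. The action of $\Gal$ on $k$ normalizes this action, through a character $\Gal\to\Z_p^\times$. We get a Galois structure with group $K(\Z_p,n)\rtimes\Gal$, hence a lift $B_m$.

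Suppose that $B_m\simeq B_{m'}$, and let $\alpha$ be the induced automorphism of $\kappa$. By Theorem \ref{classification}, $\alpha$ matches the two Kummer torsors over $\kappa^s$ up to an element $c\in\Z_p^\times$. The group $1+u\F_q[[u]]$ injects into $\lim_a(\kappa^s)^\times/p^a$, and every automorphism of $\kappa$ preserves the valuation \cite[\S6]{VK}. So $\alpha(1+u^m)=(1+u^{m'})^c$, and therefore $m=m'$.
\end{proof}

\end{document}
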